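\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NS{\mathrm{NS}}
\newcommand\Mon{\mathrm{Mon}}
\newcommand\rE{\mathrm{E}}
\newcommand\rO{\mathrm{O}}
\newcommand\rT{\mathrm{T}}

\title{Potential density for hyper-K\"ahler varieties with a Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study rational points on hyper-K\"ahler varieties over number fields. For each of the known deformation types, we prove that rational points are potentially dense as soon as the variety has a Lagrangian fibration or, more generally, a nonzero isotropic divisor class. In particular, this holds whenever the geometric Picard number is at least $5$. This extends the theorem of Bogomolov and Tschinkel on elliptic $K3$ surfaces to all dimensions.

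The main step is to dominate the given variety by a hyper-K\"ahler variety with two transverse Lagrangian fibrations, whose period is obtained from the original one by a rational Eichler transvection. Applications include Hilbert squares of $K3$ surfaces of degree $2m^2$ and the intermediate Jacobian fibration of every smooth cubic fourfold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Potential density for hyper-K\"ahler varieties}
Let $X$ be a variety over a field $K$. One says that rational points are \emph{potentially dense} on $X$ if $X(L)$ is Zariski dense for some finite extension $L/K$. This is expected for every variety of Kodaira dimension zero over a number field (cf.~\cite{Cam04}). By the Beauville--Bogomolov decomposition, one of the basic cases is

\begin{conjecture}\label{conj}
Rational points are potentially dense on every smooth projective hyper-K\"ahler variety over a number field.
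\end{conjecture}

This is clear for varieties dominated by an abelian variety. The principal further cases in the literature are the following:
\begin{itemize}
\item (Bogomolov--Tschinkel \cite{BT00}) $K3$ surfaces which are elliptic or have an infinite automorphism group, and hence their Hilbert schemes,
\item (Hassett--Tschinkel \cite{HT00}) the Hilbert scheme $S^{[n]}$ of an arbitrary $K3$ surface $S$, for a suitable $n$ depending on $S$,
\item (Amerik--Voisin \cite{AV08}, Amerik--Bogomolov--Rovinsky \cite{ABR11}) the varieties of lines of many cubic fourfolds,
\item (Amerik \cite{Ame11}) the Hilbert squares of certain $K3$ surfaces of Picard number two.
\end{itemize}
In dimension greater than two, these results rely on an explicit description of the variety. Our main result is a criterion which involves only the N\'eron--Severi lattice with its Beauville--Bogomolov form.

\begin{theorem}\label{thm:main}
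Let $K\subseteq \CC$ be a subfield, for instance a number field. Let $X$ be a smooth projective variety over $K$ such that $X_\CC$ is hyper-K\"ahler of $K3^{[n]}$, generalized Kummer, $\mathrm{OG}6$ or $\mathrm{OG}10$ type. If $\NS(X_\CC)$ contains a nonzero isotropic class, then rational points are potentially dense on $X$. In particular, this holds if $X_\CC$ admits a Lagrangian fibration.
\end{theorem}

Nothing is assumed about sections, singular fibres or the Mordell--Weil group. By Meyer's theorem, an indefinite lattice of rank at least $5$ is isotropic. Thus we get

\begin{corollary}\label{cor:five}
Conjecture \ref{conj} holds for all hyper-K\"ahler varieties of the above types with geometric Picard number at least $5$.
\end{corollary}

The deformation type enters only through condition $(\ast)$ of \S\ref{subsec:syz}, a form of the hyper-K\"ahler SYZ conjecture. Both statements are proved for every deformation type satisfying $(\ast)$.

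\subsection{Domination by varieties with two fibrations}
Theorem \ref{thm:main} is deduced from a geometric statement.

\begin{theorem}\label{thm:dom}
Let $X$ be a complex projective hyper-K\"ahler manifold of dimension $2n$ whose deformation type satisfies $(\ast)$. Assume that $\NS(X)$ contains a nonzero isotropic class. Then there exist a projective hyper-K\"ahler manifold $Y$ of the same deformation type, a dominant rational map $Y\dashrightarrow X$, and two rational Lagrangian fibrations $\pi_1,\pi_2:Y\dashrightarrow \PP^n$ such that
$$(\pi_1,\pi_2):Y\dashrightarrow \PP^n\times\PP^n$$
is dominant.
\end{theorem}

Let us compare this with earlier work. To produce rational points on an abelian fibration, one needs a multisection which has many rational points and generates the fibres \cite{HT00}. For elliptic $K3$ surfaces, Bogomolov and Tschinkel \cite{BT00} found such multisections as images of rational curves on Tate--Shafarevich twists. We keep their idea of passing to a twist, but we choose one which acquires a second fibration. Its fibres are abelian multisections, and they cover the variety. We may therefore pick one through any general point, and no study of torsion multisections is needed.

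Pairs of fibrations were used for rational points on Enriques surfaces in \cite{BT98}, and for the Kobayashi pseudometric of hyper-K\"ahler manifolds in \cite{KLV14}. The theory of twists of Lagrangian fibrations and of their periods is due to Markman \cite{Mar14}, Verbitsky \cite{Ver15} and Abasheva--Rogov \cite{AR21}.

\subsection{Hilbert schemes and cubic fourfolds}
Theorem \ref{thm:main} also applies to many varieties of Picard number two. For instance, we have

\begin{corollary}\label{cor:ex}
Over a number field, rational points are potentially dense on
\begin{enumerate}
\item the Hilbert scheme $S^{[n]}$, $n\geq 2$, if $S$ is a $K3$ surface of degree $2d$ and $d(n-1)$ is a square, or if $S$ has geometric Picard number at least $4$;
\item the family of intermediate Jacobians of the smooth hyperplane sections of any smooth cubic fourfold.
\end{enumerate}
\end{corollary}

\subsection*{Organization of the paper}
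Section \ref{sec:lag} collects the facts we need on Lagrangian fibrations and shows that two fibrations with different classes are transverse. In Section \ref{sec:twist}, we construct dominant meromorphic maps between degenerate twistor deformations. Theorem \ref{thm:dom} is proved in Section \ref{sec:eichler}, and Theorem \ref{thm:main} in Section \ref{sec:arith}. Section \ref{sec:small} contains the proof of Corollary \ref{cor:ex} and describes the cases which remain open.

\section{Lagrangian fibrations}\label{sec:lag}

\subsection{Lattices and monodromy}
A hyper-K\"ahler manifold is a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. We write $\dim X=2n$, and denote by $(-,-)$ the Beauville--Bogomolov form on $\Lambda=H^2(X,\ZZ)$. It satisfies the Fujiki relation $\int_X\gamma^{2n}=c_X(\gamma,\gamma)^n$ with $c_X>0$. Hence
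\begin{equation}\label{eq:fujiki}
\binom{2n}{n}\int_X e^n\ell^n=2^nc_X\,(e,\ell)^n\qquad\text{if } (e,e)=(\ell,\ell)=0.
\end{equation}
We have $\NS(X)=\sigma^\perp\cap\Lambda$, and we set $\rT(X)=\NS(X)^\perp\subseteq\Lambda$.

The manifold $X$ is projective if and only if $\NS(X)$ contains a class of positive square. In this case $\NS(X)$ is hyperbolic, and $\rT(X)$ is non-degenerate of rank at least $2$. A bimeromorphic map between hyper-K\"ahler manifolds is an isomorphism in codimension one and induces a Hodge isometry on $H^2$. See \cite{Huy99} for these facts.

Let $\Mon^2(X)\subseteq \rO(\Lambda)$ be the group of parallel transport operators from $X$ to itself.

\begin{theorem}[{\cite{Ver13}, \cite[Theorem 1.3]{Mar11}; see also \cite{BL22}}]\label{thm:torelli}
Assume $b_2(X)\geq 5$.
\begin{enumerate}
\item $\Mon^2(X)$ has finite index in $\rO(\Lambda)$.
\item If $X'$ is hyper-K\"ahler and some parallel transport operator $H^2(X,\ZZ)\to H^2(X',\ZZ)$ is an isomorphism of Hodge structures, then $X$ and $X'$ are bimeromorphic.
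\end{enumerate}
\end{theorem}

\subsection{Isotropic classes}\label{subsec:syz}
By a \emph{Lagrangian fibration} we mean a surjective holomorphic map $\pi:X\to\PP^n$ with connected fibres whose smooth fibres are Lagrangian. These fibres are abelian varieties. A \emph{rational Lagrangian fibration} is a birational map to a hyper-K\"ahler manifold followed by a Lagrangian fibration. Its \emph{class} is the primitive vector of $\NS(X)$ on the ray spanned by the pullback of a hyperplane. This vector is isotropic.

Let $\overline{\mathcal{BK}}(X)$ be the closure of the birational K\"ahler cone.

\begin{definition}
A deformation type satisfies condition $(\ast)$ if $b_2\geq 5$ and, for every projective $X$ of this type, every primitive isotropic class in $\NS(X)\cap\overline{\mathcal{BK}}(X)$ is the class of a rational Lagrangian fibration.
\end{definition}

\begin{theorem}\label{thm:syz}
The $K3^{[n]}$, generalized Kummer, $\mathrm{OG}6$ and $\mathrm{OG}10$ types satisfy $(\ast)$.
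\end{theorem}

For $K3$ surfaces this is classical. For the two infinite series it is proved in \cite{Mat17}, building on \cite{BM14,Mar14,Yos16}, and for O'Grady's types in \cite{MR21,MO22}. Recent work on the SYZ conjecture and on the base of a fibration for arbitrary deformation types is discussed in \cite{EM26}; we do not use it.

The following lemma is well known.

\begin{lemma}\label{lem:weyl}
Let $X$ be projective and let $u\in\NS(X)$ be a nonzero class in the closure of the positive cone. Then there is $w\in\rO(\Lambda)$, acting as the identity on $\rT(X)$, such that $w(u)\in\overline{\mathcal{BK}}(X)$.
\end{lemma}

\begin{proof}
Fix an ample class $h$, so that $(h,u)$ is a positive integer. Suppose that $(u,D)<0$ for a prime divisor $D$. Then $D$ is not in the closed positive cone, so $(D,D)<0$. The reflection $s_D$ is integral by \cite[Theorem 1.1]{Mar13}. It fixes $\rT(X)$ pointwise, preserves the positive cone, and satisfies $(h,s_D(u))<(h,u)$. After finitely many such steps, we reach a class which pairs non-negatively with every prime divisor. It lies in $\overline{\mathcal{BK}}(X)$ by \cite[Proposition 4.2]{Huy03}.
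\end{proof}

\subsection{Multiplication maps}\label{subsec:mult}
Let $B$ be a smooth variety over an algebraically closed field of characteristic zero, and let $W\to B$ be a torsor under an abelian scheme $P\to B$. The union of the smooth fibres of a projective Lagrangian fibration is an example. After shrinking $B$, we can choose a closed subvariety $Z\subseteq W$ which is finite \'etale over $B$, say of degree $m\geq 1$. We obtain a morphism
\begin{equation}\label{eq:theta}
\theta:W\to P,\qquad \theta(y)=\sum_{y'\in Z_b}(y-y')\quad\text{for } y\in W_b.
\end{equation}
It satisfies $\theta(g+y)=mg+\theta(y)$, so it is finite and surjective on each fibre.

For a positive integer $k=1+jm$, set $\mu_k(y)=j\theta(y)+y$. Then $\mu_k:W\to W$ is a surjective morphism over $B$, and
\begin{equation}\label{eq:mu}
\mu_k(g+y)=kg+\mu_k(y)\qquad\text{for } g\in P_b,\ y\in W_b.
\end{equation}

\subsection{Transversality}
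Two regular Lagrangian fibrations with different classes are transverse by \eqref{eq:fujiki}. Our fibrations will be regular on different birational models, and this requires one more argument.

\begin{proposition}\label{prop:transverse}
Let $Y$ be a projective hyper-K\"ahler manifold with rational Lagrangian fibrations $\pi_1,\pi_2$ of classes $e,\ell$. If $(e,\ell)>0$, then $(\pi_1,\pi_2):Y\dashrightarrow\PP^n\times\PP^n$ is dominant.
\end{proposition}

\begin{proof}
We may assume that $\pi_2$ is a morphism. The map $\pi_1$ is a morphism on an open set $Y'$ whose complement has codimension at least two. Choose a dense Zariski open set $Y^\circ\subseteq Y'$ on which $\pi_1$ and $\pi_2$ are submersions with Lagrangian fibres, and on which $(\pi_1,\pi_2)$ has constant rank $2n-r$. We have to show that $r=0$.

Let $A=\pi_2^{-1}(b)$ be a general fibre. It is an abelian variety, it meets $Y^\circ$, and $A\setminus Y'$ has codimension at least two in $A$. Each covector $\alpha\in T_b^*\PP^n$ defines a holomorphic vector field $v_\alpha$ on $A$ by $\iota_{v_\alpha}\sigma=\pi_2^*\alpha$. Like every holomorphic vector field on $A$, it is translation invariant.

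Take $y\in A\cap Y^\circ$, and let $A'$ be a small analytic neighbourhood of $y$ in the fibre of $\pi_1$. The map $\pi_2|_{A'}$ has constant rank $n-r$. So we may assume that its image is a submanifold $S\ni b$, and that $A\cap A'$ is a connected manifold of dimension $r$. At every point $y'\in A\cap A'$ we have
$$T_{y'}A+T_{y'}A'=(d\pi_2)^{-1}(T_bS).$$
Both summands are Lagrangian. Taking orthogonal complements with respect to $\sigma$ gives
$$T_{y'}A\cap T_{y'}A'=\{v_\alpha(y')\mid \alpha|_{T_bS}=0\}.$$
Thus the tangent space of $A\cap A'$ is constant under the trivialization of $T_A$. In other words, the fibre of $\pi_1|_A$ through $y$ is linear near $y$. The closure of its irreducible component through $y$ is then stable under an $r$-dimensional family of translations. It is therefore a coset of an abelian subvariety $G_y\subseteq A$ of dimension $r$.

As $A$ has only countably many abelian subvarieties, a single $G$ occurs as $G_y$ for a Zariski dense set of points $y$. It follows that $d\pi_1$ annihilates $\mathrm{Lie}(G)$ on all of $A\cap Y'$. Let $D\subset Y$ be the closure of the preimage under $\pi_1$ of a general hyperplane. Every component of $D|_A$ meets $Y'$, hence is $G$-invariant. So $D|_A$ is pulled back from $A/G$. If $r>0$, this forces $D^n\cdot A=0$. But $D^n\cdot A$ is a positive multiple of $\int_Y e^n\ell^n$, which is positive by \eqref{eq:fujiki}. Hence $r=0$.
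\end{proof}

\section{Degenerate twistor deformations}\label{sec:twist}

Throughout this section, $X$ is a projective hyper-K\"ahler manifold and $\pi:X\to\PP^n$ is a Lagrangian fibration of class $e$. We recall the deformations of \cite{Ver15} in the form of Tate--Shafarevich twists (cf.~\cite{Mar14,AR21}), since we need explicit charts.

\subsection{Translations}
Let $U\subseteq\PP^n$ be open and let $\alpha$ be a smooth $(1,0)$-form on $U$. Define a vector field $v_\alpha$ of type $(1,0)$ on $\pi^{-1}(U)$ by $\iota_{v_\alpha}\sigma=\pi^*\alpha$. It is tangent to the smooth fibres because they are Lagrangian. By continuity, $d\pi(v_\alpha)=0$ everywhere. As $\pi$ is proper, the real vector field $v_\alpha+\overline{v_\alpha}$ is complete. We denote its time one flow by
$$\Phi(\alpha):\pi^{-1}(U)\to\pi^{-1}(U).$$

\begin{lemma}\label{lem:flow}
The diffeomorphism $\Phi(\alpha)$ preserves each fibre of $\pi$ and acts on each smooth fibre by a translation. Moreover,
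\begin{enumerate}
\item $\Phi(\alpha+\beta)=\Phi(\alpha)\circ\Phi(\beta)$;
\item if $\alpha$ is holomorphic, then $\Phi(t\alpha)(y)$ is holomorphic in $(t,y)\in\CC\times\pi^{-1}(U)$;
\item $\Phi(\alpha)^*\sigma=\sigma+\pi^*d\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a smooth fibre $\pi^{-1}(b)$, the field $v_\alpha$ depends only on $\alpha(b)$ and is holomorphic, hence translation invariant. This proves the first assertion. It also proves (1) on the union of the smooth fibres, which is dense. In (2), the map in question is the flow of the holomorphic vector field $v_\alpha$. Finally, the Lie derivative of $\sigma$ along $v_\alpha+\overline{v_\alpha}$ is $\pi^*d\alpha$. This form is invariant under the flow, and (3) follows by integration.
\end{proof}

\subsection{The family of twists}
Let $U_i=\{z_i\neq0\}$ be the standard charts of $\PP^n$. For a real constant $c>0$, put
$$\alpha_i=-c\sqrt{-1}\;\partial\log\sum_{j=0}^n|z_j/z_i|^2\qquad\text{on } U_i.$$
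The forms $d\alpha_i$ glue to a positive multiple $\eta$ of the Fubini--Study form. We choose $c$ so that $[\pi^*\eta]=e$. The differences $\alpha_i-\alpha_j=-c\sqrt{-1}\,d\log(z_j/z_i)$ are holomorphic.

\begin{definition}
For $t\in\CC$, let $X_t$ be the differentiable manifold $X$, endowed with the complex structure for which the maps
$$\Phi(t\alpha_i):\pi^{-1}(U_i)\to \pi^{-1}(U_i)\subset X$$
are holomorphic charts.
\end{definition}

By Lemma \ref{lem:flow}, the transition maps are $\Phi(t(\alpha_i-\alpha_j))$, and the $X_t$ form a smooth proper holomorphic family over $\CC$ with $X_0=X$. The form
\begin{equation}\label{eq:period}
\sigma_t=\sigma+t\,\pi^*\eta,\qquad [\sigma_t]=[\sigma]+te,
\end{equation}
is holomorphic symplectic on $X_t$, since it equals $\Phi(t\alpha_i)^*\sigma$ over $U_i$. A holomorphic symplectic form determines the complex structure, so $X_t$ is the degenerate twistor deformation of \cite{Ver15}. The map $\pi:X_t\to\PP^n$ is holomorphic, and is isomorphic over each $U_i$ to the original fibration.

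\begin{theorem}[Soldatenkov--Verbitsky \cite{SV24}]\label{thm:kahler}
Degenerate twistor deformations of a compact hyper-K\"ahler manifold are K\"ahler. That is, $X_t$ is K\"ahler for every $t\in\CC$.
\end{theorem}

Consequently each $X_t$ is hyper-K\"ahler, and $\pi:X_t\to\PP^n$ is a Lagrangian fibration of class $e$. The identity of $\Lambda$ is a parallel transport operator from $X$ to $X_t$.

\subsection{Multiplication maps between twists}
Apply \S\ref{subsec:mult} to $\pi$ over a dense Zariski open set $B\subseteq\PP^n$. This gives an integer $m\geq1$ and maps $\mu_k:\pi^{-1}(B)\to\pi^{-1}(B)$.

\begin{proposition}\label{prop:mult}
For every $t\in\CC$ and every positive integer $k\equiv1 \bmod m$, the map $\mu_k$ defines a dominant meromorphic map $X_t\dashrightarrow X_{kt}$.
\end{proposition}

\begin{proof}
Since $\Phi(t\alpha_i)$ acts by translations, \eqref{eq:mu} gives
$$\Phi(kt\alpha_i)\circ\mu_k\circ\Phi(t\alpha_i)^{-1}=\mu_k\qquad\text{over } U_i\cap B.$$
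So in the charts of $X_t$ and $X_{kt}$ over $U_i$, our map is the restriction of the rational self-map $\mu_k$ of $X$. It is therefore holomorphic and surjective over $B$. The closure of its graph is analytic over every $U_i$, hence analytic in $X_t\times X_{kt}$.
\end{proof}

\section{Eichler transvections and the second fibration}\label{sec:eichler}

We keep the notation of Section \ref{sec:twist}, and write $\rT=\rT(X)$. We look for $t$ and $k$ such that $X_{kt}$ is bimeromorphic to $X$, while $X_t$ has a second fibration.

\subsection{Periods of twists}
For $x\in\rT_\QQ$, the Eichler transvection \cite{Eic52} attached to $e$ and $x$ is the isometry of $\Lambda_\QQ$ given by
$$\rE_x(\gamma)=\gamma+(\gamma,e)\,x-(\gamma,x)\,e-\tfrac12(x,x)(\gamma,e)\,e.$$
One has $\rE_x\circ\rE_{x'}=\rE_{x+x'}$, and $\rE_x\in\rO(\Lambda)$ for $x\in2\rT$. Set $t(x)=-(\sigma,x)\in\CC$. By \eqref{eq:period},
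\begin{equation}\label{eq:eichler}
\rE_x[\sigma]=[\sigma_{t(x)}].
\end{equation}
It follows that
\begin{equation}\label{eq:NS}
\NS(X_{t(x)})_\QQ=\rE_x(\NS(X)_\QQ),\qquad \rT(X_{t(x)})_\QQ=\rE_x(\rT_\QQ).
\end{equation}
In particular, $X_{t(x)}$ is projective for every $x\in\rT_\QQ$.

\begin{lemma}\label{lem:bir}
Assume $b_2(X)\geq5$. There is a subgroup $\rT_0\subseteq2\rT$ of finite index such that $X_{t(x)}$ is birational to $X$ for all $x\in\rT_0$.
\end{lemma}

\begin{proof}
Let $\rT_0$ be the preimage of $\Mon^2(X)$ under the homomorphism $2\rT\to\rO(\Lambda)$, $x\mapsto\rE_x$. It has finite index by Theorem \ref{thm:torelli} (1). For $x\in\rT_0$, the map $\rE_x:H^2(X,\ZZ)\to H^2(X_{t(x)},\ZZ)$ is a parallel transport operator. It preserves the Hodge structures by \eqref{eq:eichler}, so Theorem \ref{thm:torelli} (2) applies.
\end{proof}

\subsection{A second isotropic class}
Choose a primitive isotropic class $f\in\NS(X)$ with $d:=(e,f)>0$. For example, take the primitive vector on the ray of $2(h,e)h-(h,h)e$, where $h$ is ample. This class need not give a new fibration on $X$, because the isometry in Lemma \ref{lem:weyl} may send $f$ to $e$. This happens for a general elliptic $K3$ surface with a section. The key point is that a congruence rules it out after twisting.

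\begin{lemma}\label{lem:key}
Let $x\in2\rT$ with $(x,x)=2a\neq0$, and let $p>2(|a|d+1)$ be a prime. Set $Y=X_{t(x/p)}$ and
$$u=p^2f+pd\,x-ad\,e\in\Lambda.$$
Then
\begin{enumerate}
\item $u$ is a primitive isotropic class in $\NS(Y)$, and $(e,u)>0$;
\item if $w\in\rO(\Lambda)$ acts as the identity on $\rT(Y)$, then $w(u)\neq\pm e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $u=p^2\,\rE_{x/p}(f)$. So $u$ is isotropic, it lies in $\NS(Y)$ by \eqref{eq:NS}, and $(e,u)=p^2d$. The isometry $\rE_{x/p}$ is an automorphism of $\Lambda\otimes\ZZ[1/p]$ and $f$ is primitive. Hence no prime other than $p$ divides $u$. Also $u\equiv-ad\,e \bmod p\Lambda$, where $p\nmid ad$ and $e$ is primitive. Thus $u$ is primitive.

For (2), consider
$$\tau=p\,\rE_{x/p}(x)=p\,x-2a\,e.$$
It lies in $\rT(Y)$ by \eqref{eq:NS}, and
$$d\tau\equiv-2ad\,e\equiv2u \mod p\Lambda.$$
Suppose that $w(u)=\pm e$. Applying $w$ to the congruence $d\tau\equiv 2u$ and using $w(\tau)=\tau$, we get
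$$-2ad\,e\equiv\pm2e \mod p\Lambda.$$
So $p$ divides $2(ad\pm1)$. As $x\in2\rT$, the integer $a$ is even, and therefore $ad\pm1\neq0$. This contradicts $p>2(|a|d+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dom}}
Up to sign, a nonzero isotropic class lies in the closed positive cone. By Lemma \ref{lem:weyl} and $(\ast)$, we may replace $X$ by a birational hyper-K\"ahler model which has a Lagrangian fibration $\pi:X\to\PP^n$. Let $e$ be its class, and let $m$ be as in Proposition \ref{prop:mult}.

Since $\rT$ is nonzero and non-degenerate, there is $x\in\rT_0$ with $(x,x)=2a\neq0$. By Dirichlet's theorem, there is a prime $p\equiv1\bmod m$ with $p>2(|a|d+1)$. Then $Y=X_{t(x/p)}$ is a projective hyper-K\"ahler manifold deformation equivalent to $X$. As $p\cdot t(x/p)=t(x)$, Proposition \ref{prop:mult} and Lemma \ref{lem:bir} give dominant meromorphic maps
$$Y\overset{\mu_p}{\dashrightarrow}X_{t(x)}\overset{\sim}{\dashrightarrow}X.$$
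Their composition is a rational map, because $X$ and $Y$ are projective.

Let $\pi_1:Y\to\PP^n$ be the fibration of class $e$, and let $u$ be the class in Lemma \ref{lem:key}. As $e$ is nef on $Y$ and $(e,u)>0$, the isotropic class $u$ lies in the closed positive cone of $Y$. By Lemma \ref{lem:weyl}, there is $w\in\rO(\Lambda)$, trivial on $\rT(Y)$, such that $\ell=w(u)\in\overline{\mathcal{BK}}(Y)$. By $(\ast)$, $\ell$ is the class of a rational Lagrangian fibration $\pi_2$ on $Y$.

Lemma \ref{lem:key} shows that the primitive classes $e$ and $\ell$ are not proportional. Both lie in the closed positive cone, so $(e,\ell)>0$. By Proposition \ref{prop:transverse}, $(\pi_1,\pi_2)$ is dominant. \qed

\begin{remark}
Theorem \ref{thm:kahler} is only needed when $\rT$ has rank two. If the rank is at least three, then the image of the injective homomorphism $t:\rT_0\to\CC$ is not discrete. So we can take $x\neq0$ with $t(x)$ arbitrarily small, and then $(x,x)<0$. The whole proof then takes place near $t=0$, where $X_t$ is K\"ahler by the stability theorem of Kodaira and Spencer.
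\end{remark}

\section{Proof of Theorem \ref{thm:main} and generalizations}\label{sec:arith}

In this section, $K$ is a subfield of $\CC$ and $\overline K\subseteq\CC$ is its algebraic closure. Varieties are geometrically irreducible.

\subsection{Varieties with two abelian fibrations}
We call a point of an abelian variety a \emph{generator} if its multiples are Zariski dense. We need a standard fact (cf.~\cite{HT00}).

\begin{lemma}\label{lem:gen}
Let $A$ be an abelian variety over $\overline K$. Then the generators in $A(\overline K)$ are Zariski dense. In particular, rational points are potentially dense on $A$.
\end{lemma}

\begin{proof}
Up to isogeny, $A=\prod A_i^{n_i}$ with the $A_i$ simple and pairwise non-isogenous. Each group $A_i(\overline K)$ has infinite rank by \cite{FJ74}, so it contains $n_i$ points which are linearly independent over $\mathrm{End}(A_i)$. Together they form a point of $A$ which no nonzero endomorphism annihilates. By Poincar\'e reducibility, this point is a generator. All its nonzero multiples are generators as well.
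\end{proof}

The next result is a variant of the multisection method of \cite{BT98,HT00}.

\begin{proposition}\label{prop:double}
For $i=1,2$, let $\pi_i:W_i\to B_i$ be a torsor under an abelian scheme $P_i$ over a smooth $\overline K$-variety $B_i$. Let $Y^\circ$ be a nonempty variety with open immersions into $W_1$ and $W_2$ such that $(\pi_1,\pi_2):Y^\circ\to B_1\times B_2$ is smooth. Then rational points are potentially dense on $Y^\circ$.
\end{proposition}

\begin{proof}
After shrinking $B_1$ and $Y^\circ$, we have the morphism $\theta:W_1\to P_1$ of \eqref{eq:theta}. Choose $b\in B_1(\overline K)$ in the image of $Y^\circ$. The set $\theta(Y^\circ\cap\pi_1^{-1}(b))$ contains a dense open subset of $(P_1)_b$. By Lemma \ref{lem:gen}, there is $y\in Y^\circ(\overline K)$ over $b$ such that $\theta(y)$ is a generator of $(P_1)_b$.

Let $A$ be the fibre of $\pi_2$ through $y$, and put $A^\circ=A\cap Y^\circ$. This is a dense open subset of an abelian variety, and $\pi_1:A^\circ\to B_1$ is smooth, hence dominant. Consider the abelian scheme $Q=P_1\times_{B_1}A^\circ$ over $A^\circ$. It has a section $s$ given by $\theta|_{A^\circ}$, and a dominant morphism
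$$\Theta:Q\to W_1,\qquad (g,y')\mapsto g+y'.$$

We claim that the sections $js$, $j\in\ZZ$, have Zariski dense union in $Q$. If not, they lie in a proper algebraic subgroup of the generic fibre of $Q$. By Poincar\'e reducibility, some nonzero endomorphism $q$ of this fibre satisfies $q\circ s=0$. Since $A^\circ$ is normal, $q$ extends to an endomorphism of $Q$ by \cite[Chapter I, Proposition 2.7]{FC90}. By rigidity, this extension is nonzero on every fibre. Over the point $y$ it annihilates the generator $\theta(y)$, which is absurd. This proves the claim.

By Lemma \ref{lem:gen}, there is a finite extension $L/K$ over which all these data are defined and for which $A^\circ(L)$ is Zariski dense. By the claim, the points $js(y')$ with $j\in\ZZ$ and $y'\in A^\circ(L)$ are Zariski dense in $Q$. Their images under $\Theta$ form a Zariski dense subset of $W_1(L)$.
\end{proof}

\subsection{Descent to $\overline K$}
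We prove a slightly stronger statement than Theorem \ref{thm:main}.

\begin{theorem}\label{thm:strong}
Let $X$ be a complex projective hyper-K\"ahler manifold whose deformation type satisfies $(\ast)$, and assume that $\NS(X)$ contains a nonzero isotropic class. Let $V$ be a variety over $K$ admitting a dominant rational map $X\dashrightarrow V_\CC$. Then rational points are potentially dense on $V$.
\end{theorem}

\begin{proof}
Take $Y$, $\pi_1$ and $\pi_2$ as in Theorem \ref{thm:dom}. Let $W_i\to B_i$ be the union of the smooth fibres on a birational model of $Y$ where $\pi_i$ is regular. It is a torsor under an abelian scheme $P_i$. By generic smoothness, there is a dense open set $Y^\circ\subseteq Y$ with open immersions into $W_1$ and $W_2$, on which the maps
$$Y^\circ\to B_1\times B_2\qquad\text{and}\qquad Y^\circ\to V_\CC$$
are smooth morphisms.

These varieties, group laws, actions and morphisms are defined over a finitely generated $\overline K$-subalgebra $R\subseteq\CC$, where we take the constant model $V\times_K\mathrm{Spec}\,R$ for $V_\CC$. After inverting a nonzero element of $R$, all the stated properties hold over $R$, and all the varieties have nonempty geometrically irreducible fibres. Specialize at a $\overline K$-point of $\mathrm{Spec}\,R$. We obtain a variety over $\overline K$ which satisfies the hypotheses of Proposition \ref{prop:double} and has a smooth, hence dominant, morphism to $V_{\overline K}$. This morphism is defined over a finite extension of $K$, and the assertion follows.
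\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:strong} and Theorem \ref{thm:syz}.

\section{Hyper-K\"ahler varieties with small Picard number}\label{sec:small}

\subsection{Proof of Corollary \ref{cor:ex}}
For (1), recall that $\NS(S^{[n]}_\CC)=\NS(S_\CC)\oplus\ZZ\delta$ with $(\delta,\delta)=-2(n-1)$. If $H$ is a polarization with $H^2=2d$ and $d(n-1)=r^2$, then $(n-1)H-r\delta$ is isotropic. If $S_\CC$ has Picard number at least $4$, then Corollary \ref{cor:five} applies.

For (2), the family is defined over the ground field as the relative Albanese variety of the Fano surfaces of lines. Over $\CC$, it has a projective hyper-K\"ahler compactification of $\mathrm{OG}10$ type with a Lagrangian fibration. This is proved in \cite{LSV17} for a general cubic and in \cite{Sac23} for every smooth cubic. We conclude by Theorem \ref{thm:strong}. \qed

\subsection{The anisotropic case}
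For the known deformation types, Conjecture \ref{conj} is now reduced to varieties whose N\'eron--Severi lattice is anisotropic, and thus of rank at most $4$. Our method does not treat them. In dimension two, Bogomolov and Tschinkel also handle anisotropic lattices when the automorphism group is infinite, by moving a rational curve. We do not extend this part of their theorem: in higher dimension, an infinite orbit of curves need not be Zariski dense.

\end{document}
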